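\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title[Symmetry of extremals and Rayleigh's conjecture]{Symmetry of extremals for high order inequalities and Rayleigh's conjecture in dimensions $n\ge5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on the Euclidean and hyperbolic spaces of dimension $n>2k$, every minimizer of a $k$-th order energy under one integral constraint is radially symmetric. The proof uses neither rearrangement nor positivity of a Green's function, and the constraint may be the volume of the support. We average the second variation over deformations that act conformally on each sphere about a well chosen center.

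As the main application, we prove Rayleigh's conjecture for the clamped plate in all dimensions $n\ge5$. More generally, for $k\ge2$ and $n>2k$ we obtain the Faber-Krahn inequality
$$\lambda(P_k,\Omega)\ge\lambda(P_k,\Omega^*),$$
where $P_k$ is the polyharmonic operator on $\R^n$ or the GJMS operator on the hyperbolic space, and $\Omega^*$ is a ball with the volume of $\Omega$. We also prove the P\'olya-Szeg\H{o} conjecture on the buckling load for $n\ge8$, and the radial symmetry of extremals of high order Gagliardo-Nirenberg and Poincar\'e-Sobolev inequalities.
\end{abstract}

\maketitle

\section{Introduction}

Let $n>2k$ and $2<p\le\frac{2n}{n-2k}$. The $k$-th order Hardy-Sobolev-Maz'ya inequality on the half space is due to Maz'ya \cite{Mazya} for $k=1$ and to Lu and Yang \cite{LY} for $k\ge2$. It is equivalent to the case $\alpha=\alpha_k:=\prod_{i=1}^k\frac{(2i-1)^2}{4}$ of the Poincar\'e-Sobolev inequality
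\begin{equation}\label{PS}
\int_{\B^n}uP_ku\,dV-\alpha\int_{\B^n}u^2\,dV\ge C\Big(\int_{\B^n}|u|^p\,dV\Big)^{2/p}
\end{equation}
for the GJMS operator $P_k$ on the hyperbolic space $\B^n$.

Lu and Tao \cite{LT} studied the existence and symmetry of its extremals. They met an obstacle common to all high order problems: symmetric rearrangement does not decrease a $k$-th order energy when $k\ge2$. Their remedy is to pass to the dual inequality and rearrange there. This requires the Green's function to be positive and radially decreasing, a property also central to the work of Li, Lu and Yang \cite{LLY}. It fails for an operator as simple as $\Delta^2+1$ on $\R^n$, and for clamped plates on general domains.

The other standard tools are limited too. The reflection method of Lopes \cite{Lopes} and Mari\c{s} \cite{Maris} does not preserve $H^k$ for $k\ge2$. The Fourier rearrangement of Lenzmann and Sok \cite{LS} works for any order, but only for even integer exponents $p$. See \cite{KR} for a recent account of the biharmonic case.

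Our first result is a symmetry theorem free of these restrictions. Throughout, $X$ is $\R^n$ or $\B^n$, and functions are real valued. We let $P_j$ be $(-\Delta)^j$ on $\R^n$ and the GJMS operator on $\B^n$. For $1\le j<n/2$, we put
$$E_j(u)=\int_XuP_ju\,dV,$$
and let $\D^j$ be the completion of $C_c^\infty(X)$ in the norm $E_j^{1/2}$.

\begin{theorem}\label{Tsym}
Let $k\ge2$, $n>2k$, $c_k>0$ and $c_1,\dots,c_{k-1}\ge0$. Let $F,G:\R\to\R$ be Borel functions with $F\ge0$, and let $a>0$. Suppose that $u$ minimizes
\begin{equation}\label{J}
\sum_{j=1}^kc_jE_j(v)+\int_XG(v)\,dV
\end{equation}
among all $v\in\bigcap_{c_j\ne0}\D^j$ with $G(v)\in L^1(X)$ and $\int_XF(v)\,dV=a$. Then $u$ is radially symmetric about some point of $X$.
\end{theorem}

The proof runs as follows. Fix a center and move every sphere about it by the same conformal flow of $\Sp^{n-1}$. There are $n$ such flows, and we add up the $n$ second variations. For a term $\int G(u)\,dV$ the sum is zero, whatever $G$ is. For $E_j$ the sum is given by an explicit multiplier, and we show that it is strictly negative when $n>2k$, unless $u$ is radial. Finally, a suitable choice of the center makes all $n$ flows preserve the constraint to first order.

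Two ingredients are borrowed. Averaging a second variation over the conformal vector fields of a sphere goes back to Lawson and Simons \cite{LaS} and Xin \cite{Xin}. Normalizing a center of mass to gain admissible test functions is the device of Hersch \cite{Hersch}, which Frank and Lieb \cite{FL} combined with a second variation. We also recall, without being able to give a precise reference, that averaged radial and angular deformations were recently used for the isoperimetric problem in rank one symmetric spaces. So we claim no novelty for the idea at first order. The point here is that it works at every order.

\begin{corollary}\label{Cor}
Let $k\ge2$ and $n>2k$. The following functions are radially symmetric about some point.
\begin{enumerate}
\item[(i)] Every extremal of the Gagliardo-Nirenberg inequality
$$\|u\|_p\le C\|\nabla^ku\|_2^\theta\|u\|_q^{1-\theta},\qquad u\in\D^k\cap L^q(\R^n),\quad 1\le q<p<\tfrac{2n}{n-2k}.$$
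\item[(ii)] Every minimizer of $\int_{\R^n}(|\Delta u|^2+\beta|\nabla u|^2+u^2)\,dx$ under $\|u\|_p=1$, where $\beta\ge0$, $n\ge5$ and $2<p<\frac{2n}{n-4}$.
\item[(iii)] Every extremal of \eqref{PS}, for every $\alpha\in(-\infty,\alpha_k)$.
\end{enumerate}
\end{corollary}

The sign condition on the $c_j$ cannot be dropped. Lenzmann and Weth \cite{LW} showed that symmetry in (ii) breaks for some $\beta<0$.

Since $F$ need not be continuous, Theorem \ref{Tsym} allows us to constrain the volume of the support. Let $\Omega\subset X$ be open with finite volume, and let $\Omega^*$ be a geodesic ball of the same volume. For an operator $L$ of order $2k$, put
$$\lambda(L,\Omega)=\inf_{u\in C_c^\infty(\Omega)\setminus\{0\}}\frac{\int uLu\,dV}{\int u^2\,dV}.$$
Rayleigh \cite{Ray} conjectured that the disc has the lowest fundamental tone among clamped plates of given area. In $\R^n$ the conjecture reads $\lambda(\Delta^2,\Omega)\ge\lambda(\Delta^2,\Omega^*)$.

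After work of Szeg\H{o} \cite{Sz} and Talenti \cite{Ta}, it was proved by Nadirashvili \cite{Na} for $n=2$ and by Ashbaugh and Benguria \cite{AB} for $n=2,3$. For $n\ge4$, Ashbaugh and Laugesen \cite{AL} obtained it up to a factor smaller than one, and Leylekian \cite{Le} obtained it under additional hypotheses on an optimal domain. On $\B^n$, Krist\'aly \cite{Kr} proved it for small domains with $n=2,3$. We know of no earlier unconditional proof for any $n\ge4$, nor of one for operators of order higher than four.

\begin{theorem}\label{TFK}
Let $X=\R^n$ or $\B^n$. Let $L=\Delta_X^2$ with $n\ge5$, or $L=P_k$ with $k\ge2$ and $n>2k$. Then every nonempty open set $\Omega\subset X$ of finite volume satisfies
$$\lambda(L,\Omega)\ge\lambda(L,\Omega^*).$$
If equality holds, then $\Omega$ is a geodesic ball up to a null set. In particular, Rayleigh's conjecture is true in $\R^n$ for every $n\ge5$.
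\end{theorem}

The case $X=\B^n$, $L=P_k$ has a direct meaning on the half space. Among open sets $\Omega\subset\R^n_+$ with a given value of $\int_\Omega x_1^{-n}dx$, balls have the smallest optimal constant in the Hardy inequality $\int_\Omega|\nabla^ku|^2dx\ge C\int_\Omega u^2x_1^{-2k}dx$.

Our last result concerns the buckling load of an open set $\Omega\subset\R^n$,
$$\Lambda(\Omega)=\inf_{u\in C_c^\infty(\Omega)\setminus\{0\}}\frac{\int|\Delta u|^2dx}{\int|\nabla u|^2dx}.$$
P\'olya and Szeg\H{o} \cite{PSz} conjectured that balls minimize it among sets of given volume. As far as we know, this has not been established in any dimension $n\ge2$. The known results give nonsharp bounds \cite{AL}, or assume that an optimal set is smooth with connected boundary. For the latter, see the argument of Weinberger and Willms presented in \cite{ABu}, and Stollenwerk and Wagner \cite{SW}.

\begin{theorem}\label{Tbuck}
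Let $n\ge8$. Every nonempty open set $\Omega\subset\R^n$ of finite volume satisfies $\Lambda(\Omega)\ge\Lambda(\Omega^*)$. If equality holds, then $\Omega$ is a ball up to a null set.
\end{theorem}

\begin{remark}
We do not settle Rayleigh's conjecture in $\R^4$, which by \cite{Na,AB} is the only Euclidean case left. Nor do we settle the buckling conjecture for $n\le7$. The condition $n>2k$ is exactly the range in which the multiplier of Proposition \ref{Ppos} is positive.
\end{remark}

\section{Preliminaries on the Euclidean and hyperbolic spaces}

\subsection{The models and the operators}
We write $X=\{x\in\R^n:\kappa|x|<1\}$ with metric $\varrho^2|dx|^2$ and volume $dV=\varrho^ndx$. For $\R^n$ we take $\kappa=0$ and $\varrho=1$. For $\B^n$ we take $\kappa=1$ and $\varrho=2/(1-|x|^2)$. The volume of a set $S$ is denoted by $|S|$. All our variational problems are invariant under isometries, so any given point may be moved to the origin.

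On $\B^n$ the GJMS operators are
$$P_1=-\Delta_X-\tfrac{n(n-2)}4,\qquad P_j=P_1(P_1+2)\cdots(P_1+j(j-1)).$$
Since $P_1\ge\frac14$, we have $\D^j=H^j(\B^n)$. Also
\begin{equation}\label{bilap}
\Delta_X^2=P_2+\Big(\frac{n(n-2)}2-2\Big)P_1+\frac{n^2(n-2)^2}{16}\qquad\text{on }\B^n.
\end{equation}
On both spaces, conformal covariance \cite[Lemma 5.1]{LY} gives
\begin{equation}\label{conf}
E_j(u)=\int g\,(-\Delta)^jg\,dx,\qquad g=\varrho^{n/2-j}u .
\end{equation}

\subsection{The energies on the cylinder}
Let $\mathcal C=\R\times\Sp^{n-1}$, and write $x=r\omega$ with $r=e^t$. Define
$$T_ju(t,\omega)=(r\varrho)^{n/2-j}u(r\omega),$$
extended by zero to $t\ge0$ if $X=\B^n$. Let $\Y_\ell$ be the space of spherical harmonics of degree $\ell$, and put
$$\gamma_\ell=\ell(\ell+n-2),\qquad\nu_\ell=\ell+\frac{n-2}2,\qquad\pi_j(z)=\prod_{i=0}^{j-1}(z-j+1+2i),\qquad\pi_0=1.$$
For $Y\in\Y_\ell$, we have $-\Delta(r^bY)=\big(\nu_\ell^2-(b+\frac{n-2}2)^2\big)r^{b-2}Y$. Iterating this gives
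$$(-\Delta)^j\big(r^{j-n/2+i\tau}Y\big)=|\pi_j(\nu_\ell+i\tau)|^2\,r^{-j-n/2+i\tau}Y.$$
For a function $v$ on $\mathcal C$, let $\hat v_\ell(\tau)\in L^2(\Sp^{n-1})$ be the unitary Fourier transform in $t$ of its $\Y_\ell$ component. By \eqref{conf},
\begin{equation}\label{mellin}
E_j(u)=e_j(T_ju),\qquad e_j(v):=\sum_{\ell\ge0}\int_\R|\pi_j(\nu_\ell+i\tau)|^2\,\|\hat v_\ell(\tau)\|^2d\tau .
\end{equation}
This holds first on $C_c^\infty(X\setminus\{0\})$, which is dense in $\D^j$ because $n>2j$, and then on all of $\D^j$.

Since $\nu_\ell-j+1\ge n/2-j>0$, the multiplier in \eqref{mellin} is comparable to $(1+\ell+|\tau|)^{2j}$. Hence $e_j^{1/2}$ is equivalent to the norm of $H^j(\mathcal C)$. Moreover $e_j$ is the form of a differential operator of order $2j$ with coefficients independent of $t$. So $e_j(v)$ is the integral of a quadratic form in the derivatives of $v$ of order at most $j$, with smooth coefficients independent of $t$.

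\subsection{Conformal vector fields on the sphere}
For $1\le i\le n$, let $Z_i$ be the gradient on $\Sp^{n-1}$ of the coordinate function $\omega_i$, and let $\phi^i_\epsilon$ be its flow. Define
$$\Phi^i_\epsilon(r\omega)=r\,\phi^i_\epsilon(\omega).$$
These maps preserve every sphere about the origin, so $T_j(u\circ\Phi_\epsilon^i)=(T_ju)\circ\phi_\epsilon^i$.

\begin{lemma}\label{Lsphere}
{\rm(a)} $\sum_iZ_i^2=\Delta_{\Sp^{n-1}}$.

{\rm(b)} Let $\mathsf m$ be the operator that acts on each $\Y_\ell$ as a scalar $m_\ell$. Then $\sum_iZ_i^*\mathsf mZ_i$ vanishes on $\Y_0$, and for $\ell\ge1$ it acts on $\Y_\ell$ as the scalar
$$\frac{\gamma_\ell}{2\nu_\ell}\big(\ell\,m_{\ell+1}+(\ell+n-2)\,m_{\ell-1}\big).$$

{\rm(c)} For $f\in L^1(X)$, the function $\epsilon\mapsto\int f\circ\Phi^i_\epsilon\,dV$ is smooth. At $\epsilon=0$,
$$\frac d{d\epsilon}\int f\circ\Phi^i_\epsilon\,dV=(n-1)\int f\,\omega_i\,dV,\qquad\sum_i\frac{d^2}{d\epsilon^2}\int f\circ\Phi^i_\epsilon\,dV=0 .$$
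\end{lemma}

\begin{proof}
(a) The tensor $\sum_iZ_i\otimes Z_i$ is the inverse metric of the sphere, and $\sum_i\nabla_{Z_i}Z_i=-\sum_i\omega_iZ_i=0$.

(b) The operator is symmetric and commutes with $O(n)$, so it is a scalar on each $\Y_\ell$. Let $Y$ be a harmonic polynomial, homogeneous of degree $\ell$, with unit norm on the sphere. The polynomial $H_i=x_iY-\frac{|x|^2}{2\nu_\ell}\partial_iY$ is harmonic of degree $\ell+1$. On the sphere,
$$Z_iY=\partial_iY-\ell x_iY=-\ell H_i+\frac{\ell+n-2}{2\nu_\ell}\,\partial_iY .$$
We have $\sum_i\|\partial_iY\|^2=\ell^2+\gamma_\ell=2\ell\nu_\ell$. So the $\Y_{\ell-1}$ components of the $Z_iY$ have total squared norm $\gamma_\ell(\ell+n-2)/(2\nu_\ell)$. Since $\sum_i\|Z_iY\|^2=\gamma_\ell$, the $\Y_{\ell+1}$ components have total squared norm $\gamma_\ell\,\ell/(2\nu_\ell)$.

(c) The integral equals $\int fJ_\epsilon\,dV$, where $J_\epsilon(\omega)$ is the Jacobian of $\phi^i_{-\epsilon}$. At $\epsilon=0$,
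$$\partial_\epsilon J_\epsilon=-\operatorname{div}Z_i=(n-1)\omega_i,\qquad\partial^2_\epsilon J_\epsilon=\operatorname{div}(Z_i\operatorname{div}Z_i)=(n-1)(n\omega_i^2-1).$$
The last expression has sum zero over $i$.
\end{proof}

\section{The proof of Theorem \ref{Tsym}}

There are three steps. In subsection \ref{s31} we compute the averaged second variation of $E_j$. In subsection \ref{s32} we determine its sign. In subsection \ref{s33} we choose the center and use minimality.

\subsection{The averaged second variation}\label{s31}
For $z=\nu+i\tau$, define
$$\sigma_j(z)=|\pi_j(z)|^2-|\pi_{j-1}(z)|^2\big(|z|^2-j(n-2-j)\big).$$
Since $\pi_j(z)=z^j+O(|z|^{j-2})$, this is a polynomial in $(\nu,\tau)$ of degree at most $2j-2$. For example,
\begin{equation}\label{s12}
\sigma_1=n-3,\qquad\sigma_2=2(n-5)\nu^2+2(n-3)\tau^2+1 .
\end{equation}
For $u\in\D^j$ and $v=T_ju$, put
\begin{equation}\label{Dj}
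D_j(u)=\sum_{\ell\ge1}\gamma_\ell\int_\R\sigma_j(\nu_\ell+i\tau)\,\|\hat v_\ell(\tau)\|^2d\tau .
\end{equation}

\begin{proposition}\label{Pavg}
Let $1\le j<n/2$ and $u\in\D^j$. Then $u\circ\Phi^i_\epsilon\in\D^j$, the function $\epsilon\mapsto E_j(u\circ\Phi^i_\epsilon)$ is smooth, and
$$\sum_{i=1}^n\frac{d^2}{d\epsilon^2}\Big|_{\epsilon=0}E_j(u\circ\Phi^i_\epsilon)=-2D_j(u).$$
\end{proposition}

\begin{proof}
Apply the chain rule in $e_j(v\circ\phi^i_\epsilon)$ and change variables by $\phi_\epsilon^i$. The result is the integral of a quadratic form in the derivatives of $v$ of order at most $j$. Its coefficients are smooth in $(\epsilon,\omega)$ and independent of $t$.

This proves the first two claims. It also shows that the second derivative at $\epsilon=0$ is a continuous quadratic form on $H^j(\mathcal C)$. The same is true of \eqref{Dj}, by the bound on the degree of $\sigma_j$. We may therefore assume that $v\in C_c^\infty(\mathcal C)$. Then
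$$\frac12\sum_i\frac{d^2}{d\epsilon^2}\Big|_{\epsilon=0}e_j(v\circ\phi^i_\epsilon)=\sum_ie_j(Z_iv,Z_iv)+\sum_ie_j(v,Z_i^2v).$$
By Lemma \ref{Lsphere}(a) and (b), the right side is a sum over $\ell\ge1$ as in \eqref{Dj}. With $z=\nu_\ell+i\tau$, its multiplier is
\begin{equation}\label{mult}
\gamma_\ell\Big[\frac{\ell\,|\pi_j(z+1)|^2+(\ell+n-2)\,|\pi_j(z-1)|^2}{2\nu_\ell}-|\pi_j(z)|^2\Big].
\end{equation}
From the definition of $\pi_j$,
\begin{equation}\label{shift}
\pi_j(z\pm1)=(z\pm j)\,\pi_{j-1}(z).
\end{equation}
Since $|z\pm j|^2=|z|^2+j^2\pm2j\nu_\ell$, we also have
$$\ell\,|z+j|^2+(\ell+n-2)\,|z-j|^2=2\nu_\ell\big(|z|^2-j(n-2-j)\big).$$
Hence \eqref{mult} equals $-\gamma_\ell\,\sigma_j(z)$.
\end{proof}

\subsection{Positivity of the multiplier}\label{s32}

\begin{proposition}\label{Ppos}
Let $n\ge4$ and $1\le j<n/2$. Then $\sigma_j(z)>0$ whenever $\operatorname{Re}z\ge n/2$. Consequently $D_j(u)\ge0$ for all $u\in\D^j$, with equality only if $u$ is radial about the origin.
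\end{proposition}

\begin{proof}
For $j=1$ see \eqref{s12}. Let $j\ge2$, and put $b=j(j-1)$ and $\rho=\pi_j/\pi_{j-1}$. For $\operatorname{Re}z>j$, neither polynomial vanishes and $|z|^2>b$. The assumption $n\ge2j+1$ gives $j(n-2-j)\ge b$. So it suffices to show that
$$H(z):=\frac{|\rho(z)|^2}{|z|^2-b}>1\qquad\text{for }\operatorname{Re}z>j .$$
By \eqref{shift},
$$\rho(z)\rho(z+1)=\frac{\pi_j(z)}{\pi_{j-1}(z+1)}\cdot\frac{\pi_j(z+1)}{\pi_{j-1}(z)}=(z+1-j)(z+j)=z(z+1)-b .$$
For $z=\nu+i\tau$, expanding gives
$$|z(z+1)-b|^2-(|z|^2-b)(|z+1|^2-b)=b(1+4\tau^2).$$
Therefore
$$H(z)H(z+1)=1+\frac{b(1+4\tau^2)}{(|z|^2-b)(|z+1|^2-b)} .$$
For fixed $\tau$, the right side is strictly decreasing in $\nu$. Thus $H(z)H(z+1)>H(z+1)H(z+2)$, that is, $H(z)>H(z+2)$. Since $H(z+2N)\to1$ as $N\to\infty$, we conclude that $H(z)>1$.

The last assertion follows from \eqref{Dj}, because $\nu_\ell\ge n/2$ for $\ell\ge1$.
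\end{proof}

The coefficient of $\nu^{2j-2}$ in $\sigma_j(\nu)$ is $j(n-2j-1)$. So positivity fails for $n\le2j$.

\subsection{Choosing the center}\label{s33}
The next statement allows coefficients of either sign, which we shall need for the buckling problem.

\begin{proposition}\label{Pcenter}
Let $n>2k$ and $c_1,\dots,c_k\in\R$. Let $F,G,a$ be as in Theorem \ref{Tsym}, and let $u$ minimize \eqref{J} in the class described there. Then, after an isometry of $X$,
$$\sum_{c_j\ne0}c_jD_j(u)\le0 .$$
\end{proposition}

\begin{proof}
Let $d$ be the geodesic distance, and put
$$h(y)=\int_XF(u(x))\big(d(y,x)-d(0,x)\big)\,dV(x),\qquad y\in X.$$
By dominated convergence, $h$ is $C^1$. Choose $R$ so that the geodesic ball of radius $R$ about $0$ carries three quarters of the integral of $F(u)$. The triangle inequality gives $h(y)\ge\frac a2d(y,0)-2Ra$. So $h$ has a minimum point, which we move to the origin. The vanishing of the gradient there says that
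\begin{equation}\label{median}
\int_XF(u)\,\omega_i\,dV=0,\qquad i=1,\dots,n .
\end{equation}

The function $F(u)$ is integrable and nonzero, so it is not constant on the connected set $X\setminus\{0\}$. Hence there is a smooth vector field $W$, compactly supported in $X\setminus\{0\}$, with $\int F(u)\operatorname{div}W\,dV\neq0$. Let $\Psi_\delta$ be its flow, and put
$$u^i_{\epsilon,\delta}=u\circ\Psi_\delta\circ\Phi^i_\epsilon .$$
Let $I^i(\epsilon,\delta)$ be the value of \eqref{J} at $u^i_{\epsilon,\delta}$, and let $K^i(\epsilon,\delta)=\int F(u^i_{\epsilon,\delta})\,dV$.

The map $\Psi_\delta\circ\Phi^i_\epsilon$ agrees with $\Phi_\epsilon^i$ outside a compact subset of $X\setminus\{0\}$. The change of variables used in Proposition \ref{Pavg} and Lemma \ref{Lsphere}(c) therefore applies again. It shows that $u^i_{\epsilon,\delta}\in\D^j$ when $c_j\ne0$, that $G(u^i_{\epsilon,\delta})\in L^1$, and that $I^i$ and $K^i$ are smooth near $(0,0)$.

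All derivatives below are taken at $(0,0)$. The numbers $I_\delta:=I^i_\delta$ and $K_\delta:=K^i_\delta$ do not depend on $i$, and $K_\delta\ne0$. By \eqref{median} and Lemma \ref{Lsphere}(c), $K^i_\epsilon=0$. The implicit function theorem gives a smooth function $\delta_i(\epsilon)$ with
$$K^i(\epsilon,\delta_i(\epsilon))=a,\qquad\delta_i(0)=\delta_i'(0)=0,\qquad\delta_i''(0)=-K^i_{\epsilon\epsilon}/K_\delta .$$
The function $\epsilon\mapsto I^i(\epsilon,\delta_i(\epsilon))$ has a minimum at $0$, so
$$I^i_{\epsilon\epsilon}-\frac{I_\delta}{K_\delta}K^i_{\epsilon\epsilon}\ge0 .$$
Now sum over $i$. By Lemma \ref{Lsphere}(c), the terms coming from $F$ and from $G$ sum to zero. By Proposition \ref{Pavg}, what remains is $-2\sum c_jD_j(u)\ge0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{Tsym}.}
Here $n\ge5$, all $c_j$ are nonnegative and $c_k>0$. Propositions \ref{Ppos} and \ref{Pcenter} force $D_k(u)=0$. Hence $u$ is radial. \hfill$\square$

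\medskip
\noindent{\it Proof of Corollary \ref{Cor}.}
Take $F(s)=|s|^p$ in all three cases. For (ii) take $G(s)=s^2$, and for (iii) take $G(s)=-\alpha s^2$.

For (i), normalize the extremal by $\|u\|_p=1$. Put $b_1=\theta/2$ and $b_2=(1-\theta)/q$, which are positive. Every competitor $v$ with $\|v\|_p=1$ satisfies
$$E_k(v)^{b_1}\big(\|v\|_q^q\big)^{b_2}\ge E_k(u)^{b_1}\big(\|u\|_q^q\big)^{b_2}.$$
By the weighted inequality of arithmetic and geometric means, $u$ minimizes
$$b_1\frac{E_k(v)}{E_k(u)}+b_2\frac{\|v\|_q^q}{\|u\|_q^q}$$
under $\|v\|_p=1$. So Theorem \ref{Tsym} applies. \hfill$\square$

\section{The proof of Theorem \ref{TFK}}

We treat three quotients $Q/N$ together. The third is needed in Section \ref{Sbuck}.
\begin{enumerate}
\item[(A)] $X=\R^n$ or $\B^n$, \ $Q=E_k$, \ $N(u)=\int u^2dV$.
\item[(B)] $X=\B^n$, $k=2$, \ $Q(u)=\int|\Delta_Xu|^2dV$, \ $N(u)=\int u^2dV$.
\item[(C)] $X=\R^n$, $k=2$, \ $Q=E_2$, \ $N=E_1$.
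\end{enumerate}
In each case $k\ge2$ and $n>2k$. For $M>0$, define
\begin{equation}\label{relaxed}
\A_M=\big\{u\in H^k(X):|\{u\ne0\}|\le M\big\},\qquad\mu=\inf_{u\in\A_M\setminus\{0\}}\frac{Q(u)}{N(u)} .
\end{equation}
Put $\mathcal R=Q-\mu N$. Then $\mathcal R\ge0$ on $\A_M$, and the minimizers of \eqref{relaxed} are the nonzero $u\in\A_M$ with $\mathcal R(u)=0$.

On $\A_M$ we have $\|u\|^2_{H^k}\le CQ(u)$. On $\B^n$ this follows from the spectral gap. On $\R^n$ it follows from the Sobolev and H\"older inequalities, which also show that every $u\in\D^k$ with $|\{u\neq0\}|\le M$ lies in $\A_M$.

\subsection{Existence of a minimizer}
Existence results of this kind are known; see for instance \cite{ABu}. We include the short proof of what we need.

\begin{proposition}\label{Pex}
In each of the cases {\rm(A)}, {\rm(B)} and {\rm(C)}, the infimum in \eqref{relaxed} is attained.
\end{proposition}

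\begin{proof}
Let $u_j\in\A_M$ satisfy $N(u_j)=1$ and $\mathcal R(u_j)\to0$. The sequence is bounded in $H^k$, and $\|u_j\|_2\ge c>0$. In case (C) the lower bound comes from $\|\nabla u_j\|_2^2\le\|u_j\|_2\|\Delta u_j\|_2$.

Fix $q\in(2,\frac{2n}{n-2})$. By H\"older's inequality and the bound on the support, $\|u_j\|_q\ge c'>0$. Cover $X$ by unit balls $B_i$ with bounded overlap. The Sobolev inequality on each ball gives
$$\|u_j\|_q^q\le C\sup_i\|u_j\|_{L^q(B_i)}^{q-2}\,\|u_j\|_{H^1}^2 .$$
After applying isometries and passing to a subsequence, we may thus assume that $u_j\rightharpoonup u\ne0$ in $H^k$, that $u_j\to u$ in $H^{k-1}_{loc}$, and that $u_j\to u$ almost everywhere. Fatou's lemma gives $u\in\A_M$.

Let $0\le\chi\in C_c^\infty(X)$. The form $\mathcal R$ is nonnegative on the linear span of $u_j$ and $\chi u_j$, because this span lies in $\A_M$. By the Cauchy-Schwarz inequality, $\mathcal R(u_j,\chi u_j)\to0$.

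Write $\nabla^k$ for $\Delta_X^{k/2}$ or $\nabla\Delta_X^{(k-1)/2}$, according to the parity of $k$. Then $\mathcal R(u_j,\chi u_j)$ is the sum of $\int\chi|\nabla^ku_j|^2dV$ and of terms with compactly supported coefficients in which one factor has at most $k-1$ derivatives. The first term is weakly lower semicontinuous, and the others converge. Hence $\mathcal R(u,\chi u)\le0$.

Finally, let $\chi$ run through cutoff functions with $\chi u\to u$ in $H^k$. This gives $\mathcal R(u)\le0$, so $u$ is a minimizer.
\end{proof}

\subsection{Radial minimizers live on a ball}

\begin{proposition}\label{Prad}
In each of the cases {\rm(A)}, {\rm(B)} and {\rm(C)}, let $u$ be a minimizer of \eqref{relaxed} that is radial about the origin. Let $B$ be the geodesic ball of volume $M$ centered at the origin. Then $u\in H_0^k(B)$, and $u\ne0$ almost everywhere in $B$.
\end{proposition}

\begin{proof}
As a function of $s=|x|^2>0$, the profile of $u$ lies in $H^k_{loc}\subset C^{k-1}$. Let $\mathcal O$ be the open set of $s>0$ at which the profile and its first $k-1$ derivatives do not all vanish. The zeros of $u$ in $\mathcal O$ are isolated. So the region corresponding to $\mathcal O$ coincides with $\{u\ne0\}$ up to a null set.

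Each component $I=(s_1,s_2)$ of $\mathcal O$ corresponds to a region of finite volume, which is therefore bounded in $X$. Let $u_I$ be the restriction of $u$ to this region, extended by zero. Then $u_I\in\A_M$ and $\mathcal R(u)=\sum_I\mathcal R(u_I)$. All the terms are nonnegative, so each $u_I$ is a minimizer.

We claim that $s_1=0$. Suppose that $s_1>0$. We construct $\tilde u\in H^k_0(B')$, where $B'$ is a ball with the same volume as the annulus corresponding to $I$, such that
\begin{equation}\label{better}
Q(\tilde u)=Q(u_I),\qquad N(\tilde u)>N(u_I).
\end{equation}
This contradicts the minimality of $u_I$.

\smallskip
{\it Case} (A). Put $m=n/2$. On functions of $s$, the Euclidean Laplacian satisfies
$$\Delta^k=4^ks^{1-m}\,\partial_s^k\,s^{m+k-1}\,\partial_s^k,$$
as one checks on powers of $s$. Let $w$ be radial with compact support, and let $g(s)$ be the profile of $\varrho^{m-k}w$. By \eqref{conf},
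\begin{equation}\label{radE}
E_k(w)=C_1\int t^{m+k-1}g^{(k)}(t)^2\,dt .
\end{equation}
Here $C_1$ and $C_2$ denote positive constants depending only on $n$, $k$ and $X$.

The volume of $\{|x|^2<s\}$ is a constant multiple of
$$y(s)=\int_0^st^{m-1}(1-\kappa t)^{-2m}dt,$$
which is an increasing convex function of $s$. Put $h(t)=(-1)^kt^{(m+k-1)/2}y'(t)^{-1/2}g^{(k)}(t)$. Then \eqref{radE} and Taylor's formula become
\begin{equation}\label{volterra}
E_k(w)=C_1\int h^2\,dy,\qquad w(s)=C_2\int_{t>s}K(s,t)\,h(t)\,dy(t),
\end{equation}
where
$$K(s,t)=(1-\kappa s)^{m-k}(1-\kappa t)^m\,(t-s)^{k-1}\,t^{1-m-k/2}.$$
Conversely, let $h\in L^2(dy)$ be supported in an interval $[0,s']$ with $\kappa s'<1$. Then \eqref{volterra} defines a function $w\in H_0^k(\{|x|^2<s'\})$ with the stated energy. Indeed, if $h\in C_c^\infty(0,s')$, then $g$ is a polynomial in $s$ near $0$, so $w$ is smooth with compact support in the ball. The general case follows by approximation.

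Let $h$ be the function associated with $u_I$. For $s\in I$, define $\tilde s<s$ by $y(\tilde s)=y(s)-y(s_1)$. This map preserves volume. Let $\tilde u$ be the function given by \eqref{volterra} with density $\tilde h(\tilde t)=|h(t)|$. Then $E_k(\tilde u)=E_k(u_I)$.

For $s<t$ in $I$, the convexity of $y$ gives $\tilde t-\tilde s\ge t-s$. Since $m>k$ and $1-m-k/2<0$, it follows that $K(\tilde s,\tilde t)>K(s,t)$. Hence $\tilde u(\tilde s)>|u_I(s)|$ wherever $u_I(s)\ne0$. This proves \eqref{better}.

\smallskip
{\it Cases} (B) {\it and} (C). Now let $y$ be the volume of the ball through $x$ centered at the origin. Let $A(y)$ be the area of its boundary, which is strictly increasing in $y$. For a radial function $w$, put $\psi=A^2\,dw/dy$. Then
$$\int|\Delta_Xw|^2dV=\int(\psi')^2dy,\qquad\int|\nabla w|^2dV=\int\frac{\psi^2}{A^2}\,dy .$$
For $w=u_I$ we have $\psi\in H_0^1(y_1,y_2)$, where $y_1>0$ and $y_2$ correspond to $s_1$ and $s_2$. On $(0,y_2-y_1)$, define
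$$\tilde u(y)=\int_y^{y_2-y_1}\frac{|\psi(\eta+y_1)|}{A(\eta)^2}\,d\eta .$$
Approximating $|\psi(\cdot+y_1)|$ in $H^1_0$ by test functions shows that $\tilde u\in H_0^2(B')$ and $Q(\tilde u)=Q(u_I)$.

Since $A(\eta)<A(\eta+y_1)$, we have $\int|\nabla\tilde u|^2dV>\int|\nabla u_I|^2dV$. For the same reason, $\tilde u(y)>|u_I(y+y_1)|$ wherever the right side is nonzero. So \eqref{better} holds in both cases.

\smallskip
The claim follows, and therefore $\mathcal O=(0,s_2)$. Thus $u$ vanishes outside a ball of volume at most $M$ centered at the origin, and $u\in H_0^k(B)$. Since $u$ minimizes $Q/N$ on $H^k_0(B)$, it solves a linear elliptic equation with analytic coefficients in $B$. Hence $u$ is real analytic in $B$, and its zero set there is null.
\end{proof}

\subsection{Conclusion of the proof}\label{s43}
Let $M=|\Omega|$, and consider case (A) or (B). Let $u$ be any minimizer of \eqref{relaxed}. Take $F$ to be the indicator function of $\R\setminus\{0\}$, and $a=|\{u\ne0\}|$. Then $u$ minimizes $\mathcal R$ under the constraint $\int F(v)\,dV=a$.

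In case (A), $\mathcal R$ has the form \eqref{J} with $G(s)=-\mu s^2$. In case (B), \eqref{bilap} shows that it has the form \eqref{J} with $c_1,c_2>0$ and $G$ a multiple of $s^2$. By Theorem \ref{Tsym}, $u$ is radial about some point.

Propositions \ref{Pex} and \ref{Prad} now give $\mu=\lambda(L,\Omega^*)$. Since $C_c^\infty(\Omega)\subset\A_M$, we obtain $\lambda(L,\Omega)\ge\lambda(L,\Omega^*)$.

Suppose that equality holds. The embedding $H_0^k(\Omega)\subset H^{k-1}(X)$ is compact, because $\Omega$ has finite volume. So the infimum on $\Omega$ is attained by some $u\in H_0^k(\Omega)$, and this $u$ minimizes \eqref{relaxed}. By the above, $u\ne0$ almost everywhere on a ball of volume $M$. Hence $\Omega$ coincides with this ball up to a null set. This proves Theorem \ref{TFK}. \hfill$\square$

\section{The proof of Theorem \ref{Tbuck}}\label{Sbuck}

We work in case (C). By scaling, we may take $M$ to be the volume of the unit ball. The argument of subsection \ref{s43} applies without change once we know that every minimizer of \eqref{relaxed} is radial. Theorem \ref{Tsym} does not give this, since $\mathcal R=E_2-\mu E_1$ has a negative coefficient. We control the negative term by a first order inequality.

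Let $\mathrm j_\beta$ be the first positive zero of the Bessel function $J_\beta$. The first two Dirichlet eigenvalues of the Laplacian on the unit ball are $\mathrm j_{n/2-1}^2$ and $\mathrm j_{n/2}^2$. The buckling load of the unit ball is $\mathrm j_{n/2}^2$, so
\begin{equation}\label{muup}
\mu\le\mathrm j_{n/2}^2 .
\end{equation}

We use the following theorem of Freitas and Henrot \cite{FH}. Among bounded open sets $U\subset\R^n$ of given volume, the infimum of $\int|\nabla w|^2/\int w^2$ over nonzero $w\in H^1_0(U)$ with $\int w=0$ is smallest for two disjoint equal balls. It implies that
\begin{equation}\label{twisted}
\int|\nabla w|^2dx\ge2^{2/n}\,\mathrm j_{n/2-1}^2\int w^2dx
\end{equation}
for every $w\in H^1(\R^n)$ with $|\{w\ne0\}|\le M$ and $\int w\,dx=0$. To reduce to a bounded open set, replace $w_+$ and $w_-$ by their symmetric decreasing rearrangements, placed on disjoint balls.

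\begin{lemma}\label{Lnum}
For $n\ge8$, we have $2(n-5)\,2^{2/n}\,\mathrm j_{n/2-1}^2>(n-3)\,\mathrm j_{n/2}^2$.
\end{lemma}

\begin{proof}
The Payne-P\'olya-Weinberger bound \cite{Th} says that the ratio of the first two Dirichlet eigenvalues is at most $1+4/n$. Applied to the ball, it gives $\mathrm j_{n/2}^2\le(1+\frac4n)\,\mathrm j_{n/2-1}^2$.

For $n\ge10$, we have $2(n-5)>(n-3)(1+\frac4n)$. For $n=9$, we have $8\cdot2^{2/9}>9>6\cdot\frac{13}9$. For $n=8$, the values $\mathrm j_3=6.3801\ldots$ and $\mathrm j_4=7.5883\ldots$ give $6\cdot2^{1/4}\,\mathrm j_3^2>290>288>5\,\mathrm j_4^2$.
\end{proof}

Let $u$ be a minimizer of \eqref{relaxed}. Apply Proposition \ref{Pcenter} with $c_2=1$, $c_1=-\mu$, $G=0$ and $F$ the indicator function of $\R\setminus\{0\}$. After a translation,
\begin{equation}\label{D2D1}
D_2(u)\le\mu D_1(u).
\end{equation}

For $1\le i<l\le n$, put
$$L_{il}=x_i\partial_l-x_l\partial_i,\qquad w_{il}=|x|^{-1}L_{il}u .$$
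The operators $L_{il}$ preserve each $\Y_\ell$, and $\sum L_{il}^*L_{il}=-\Delta_{\Sp^{n-1}}$. Moreover $T_1w_{il}=L_{il}T_2u\in H^1(\mathcal C)$ and $|w_{il}|\le|\nabla u|$, so $w_{il}\in H^1(\R^n)$.

By \eqref{mellin}, with $v=T_2u$,
$$\sum_{i<l}\int|\nabla w_{il}|^2dx=\sum_{\ell\ge1}\gamma_\ell\int_\R(\nu_\ell^2+\tau^2)\,\|\hat v_\ell(\tau)\|^2d\tau .$$
Also $\sum_{i<l}\int w_{il}^2\,dx=\int_{\mathcal C}|\nabla_{\Sp^{n-1}}T_1u|^2$. Comparing with \eqref{s12} and \eqref{Dj}, we obtain
\begin{equation}\label{Dw}
D_2(u)\ge2(n-5)\sum_{i<l}\int|\nabla w_{il}|^2dx,\qquad D_1(u)=(n-3)\sum_{i<l}\int w_{il}^2\,dx .
\end{equation}

Each $w_{il}$ vanishes almost everywhere on $\{u=0\}$, and is therefore integrable. It has mean zero on almost every sphere about the origin. So \eqref{twisted} applies to it. Combining \eqref{muup}, \eqref{twisted}, \eqref{D2D1} and \eqref{Dw} gives
$$\Big(2(n-5)\,2^{2/n}\,\mathrm j_{n/2-1}^2-(n-3)\,\mathrm j_{n/2}^2\Big)\sum_{i<l}\int w_{il}^2\,dx\le0 .$$
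By Lemma \ref{Lnum}, every $w_{il}$ vanishes, so $u$ is radial. Propositions \ref{Pex} and \ref{Prad} and the argument of subsection \ref{s43} complete the proof of Theorem \ref{Tbuck}. \hfill$\square$

\end{document}
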